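# Exact scaling function for the spreading of wave packets in band random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A wave packet is started from one site of the real symmetric Gaussian band matrix with band size $b$. We prove that its mean distance from the origin, divided by $b^2$, converges as $b\to\infty$ to an explicit function of $t/b^{3/2}$. This function has no free parameter. It describes classical diffusion, the weak-localization correction, the crossover to localization, and a $1/t$ relaxation to the steady-state value $b^2/2$.

## 1. Introduction

Band random matrices (BRM) entered the theory of quantum chaos as a statistical counterpart of the kicked rotator, and became a standard model of a thick disordered wire. Numerical work and the nonlinear sigma model indicated early on that their eigenstates are localized on the scale $b^2$ [1].

The corresponding dynamics was investigated by Izrailev, Kottos, Politi and Tsironis [2]. Their simulations showed a ballistic, a diffusive and a localized stage. They described the last two by fitting the mean square displacement to $M_\infty[1-(1+t/t_D)^{-\beta}]$, with $\beta\approx0.8$. The data suggested $t_D\sim b^2$, whereas their own estimate gave $b^{3/2}$. Later simulations [3] supported $b^{3/2}$, but could not decide between this formula and a competing fit. Non-rigorous calculations have given the steady-state profile [4], as well as the return probability and level correlations of localized wires [5].

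Rigorous results lie mostly on either side of the crossover. In units where the spectrum has width of order one, the crossover time is $b^2$. Diffusion was proved up to times $b^{1/3-\epsilon}$ in [6], and in a time-averaged form up to $b^{2-\epsilon}$ in [7]. Localization on the scale $b^2$, with a prefactor polynomial in $b$, was proved for block models in [8]. At the critical scale, the recent work [9] constructs the limiting law of eigenvalues and eigenvector mass profiles for a finite ring of complex Gaussian blocks. To our knowledge, none of these works determines the width of a packet during the crossover.

Here we determine it for precisely the model of [2], on the infinite lattice. We measure the width by the mean distance $\langle|n|\rangle$. For the second moment we obtain only a lower bound.

Several ingredients have earlier sources. The Laguerre ensemble is known to describe reflection from an absorbing waveguide in the isotropic scattering model [10]. We derive it for BRM, where isotropy is absent. Our tool is the Toda flow and its relation to the QR algorithm [11]. Its invariant measures and mean currents have been studied for tridiagonal matrices [12]. Closed differential equations for averaged characteristic polynomials, of the type used in Sec. 4.3, are classical [13].

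Section 2 states the result and the known facts we need, and Sec. 3 derives exact identities from the Toda flow. In Sec. 4 we compute the transmission when one half of the wire absorbs strongly, and in Sec. 5 we remove this absorber. Section 6 completes the proof and discusses the time regimes.

## 2. Band random matrices: definitions and main result

### 2.1 The scaling law

Let $H$ be a real symmetric matrix indexed by $\mathbb Z$, with $H_{nn'}=0$ for $|n-n'|>b$. Inside the band the entries are independent centered Gaussians of variance $1+\delta_{nn'}$. With brackets denoting the disorder average, put
$$c_n(t)=(e^{-itH})_{n0},\qquad m(b,t)=\Big\langle\sum_n|n|\,|c_n(t)|^2\Big\rangle .$$
In terms of the modified Bessel functions $I_0,I_1$, define
$$F(u)=2e^{-u}[I_0(u)+I_1(u)]-\frac{1-e^{-u}I_0(u)}{u},$$
$$\Phi(\tau)=\frac4{3\pi}\int_{-1}^1(1-x^2)^{3/2}\,F\!\left(\frac{(1-x^2)^{3/2}}{\tau}\right)dx,\qquad \Phi(0)=0. \tag{1}$$

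**Theorem.** *Let $t_D=\frac{4\sqrt2}{3}b^{3/2}$.*

*(i) Uniformly for bounded $\tau\ge0$,*
$$\lim_{b\to\infty}b^{-2}\,m(b,\tau t_D)=\Phi(\tau).$$

*(ii) For every $b$, the long-time average $m_\infty(b)$ of $m(b,t)$ exists and is at most $b(b+1)/2$. The averages of the two sides of (i) over $[0,\tau]$ converge uniformly in $0<\tau\le\infty$. In particular $m_\infty(b)/b^2\to1/2$.*

### 2.2 Notation

From now on $H$ is divided by $\sqrt b$, and time is multiplied by $\sqrt b$. The weight of $H$ is then $\exp(-b\operatorname{tr}H^2/4)$. The limiting density of states $\rho$ is the semicircle of radius $R=\sqrt8$.

Split $\mathbb Z$ into blocks $\{(k-1)b+1,\dots,kb\}$, labelled by $k$. The diagonal blocks $A_k$ of $H$ are GOE matrices. The coupling $B_k$ of block $k$ to block $k+1$ is lower triangular, and we write $B=B_0$. Let $P$ project on the sites $n\ge1$, let $P^\perp=1-P$, and let $H_+,H_-$ be the restrictions of $H$ to the two half-lines. These operators are almost surely essentially self-adjoint, by Carleman's criterion, so their truncations converge in the strong resolvent sense.

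Let $\kappa$ be one plus the largest norm of $A_k,B_k$ for $|k|\le2$. Beyond a constant, it has a tail $e^{-\mathrm{const}\cdot b\kappa^2}$. The quantities it multiplies below are polynomially bounded in $b$ and $\kappa$, so inside averages it can be treated as a constant.

With $\mu$ the spectral matrix of $H_+$ on block 1, define
$$\Gamma=B\mu B^T,\qquad \gamma=\langle\operatorname{tr}\Gamma\rangle,\qquad \Sigma(z)=\int\frac{\Gamma(d\lambda)}{\lambda-z}=X+iY .$$
The measure $\gamma$ has mass $(b+1)/2$. We denote its Stieltjes transform by $\hat\gamma$.

Until Sec. 6 we fix $|E|<R$ and set
$$\eta=s/b^2,\qquad \delta=b^{-7/8},$$
with $s$ in a compact subset of $(0,\infty)$. For a pair $y=(y_L,y_R)$ of positive absorption rates, let
$$G^y=(H-E-iy_LP^\perp-iy_RP)^{-1},\qquad T(y)=4y_Ly_R\|PG^yP^\perp\|_{HS}^2 .$$
Let $m_-$ be block 0 of $(H_--E-iy_L)^{-1}$, and put $Z_0=\overline{m_-}^{\,-1}=X_0+iY_0$. Then $Y_0\ge y_L$, and $Z_0$ is independent of $\Sigma=\Sigma(E+iy_R)$. Schur's formula gives, for the blocks $G_{kl}$ of $G^y$,
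$$G_{00}=(\bar Z_0-\Sigma)^{-1},\qquad BG_{11}B^T=\Sigma+\Sigma G_{00}\Sigma,$$
$$T=\operatorname{tr}\mathcal T,\qquad \mathcal T=4Y^{1/2}G_{00}Y_0G_{00}^*Y^{1/2}\le4Y^{1/2}(\operatorname{Im}G_{00})Y^{1/2}. \tag{2}$$

### 2.3 Known results

**(a) Wegner and Minami bounds** [14, Theorems 1 and 2]. Take a GOE matrix of size $n$ with off-diagonal variance $1/n$, and add any real symmetric matrix. The number $\mathcal N$ of eigenvalues in an interval $I$ satisfies $\langle\mathcal N\rangle\le Cn|I|$ and $\langle\mathcal N(\mathcal N-1)\rangle\le(Cn|I|)^2$.

Let $V$ be a real subspace of block $k$, chosen independently of $A_k$. Conditionally on the other blocks, it follows that
$$\langle\operatorname{tr}_V\operatorname{Im}G\rangle\le C\sqrt{b\dim V},\qquad \langle(\operatorname{tr}\operatorname{Im}G_{kk})^2\rangle\le Cb^2 . \tag{3}$$
The second bound requires an absorption of at least $1/b$ on block $k$. Both hold at any energy, and also for truncations of $H$.

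Indeed, the compression of $G$ to $V$ is $(A_V-\Sigma'-i\epsilon)^{-1}$. Here $\epsilon$ is the absorption on the block, and $\Sigma'$ is symmetric, independent of $A_V$, with $\operatorname{Im}\Sigma'\ge0$. For real $\Sigma'$, sum the quoted bounds over intervals of length $\epsilon$. In general, replace $\Sigma'$ by $\operatorname{Re}\Sigma'+\zeta\operatorname{Im}\Sigma'$. The trace of $\operatorname{Im}G$ is then bounded and harmonic for $\operatorname{Im}\zeta>0$, so Poisson's formula reduces the claim to the real case.

**(b) Global laws.** The entries $(H^k)_{nn'}$ converge in mean square to $\delta_{nn'}\int\lambda^kd\rho$, uniformly in $n,n'$. This is the moment proof of the semicircle law [15]. The empirical singular value distribution of $B$ converges to a law with no atom at zero [16].

**(c) Siegel geometry** [17]. To a symmetric matrix $\Sigma=X+iY$ with $Y>0$, associate the positive symplectic matrix
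$$g(\Sigma)=\begin{pmatrix}Y^{-1}&Y^{-1}X\\XY^{-1}&XY^{-1}X+Y\end{pmatrix}.$$
Blocks of such $2b\times2b$ matrices will carry upper indices. With $g_0=g(Z_0)$, one has the polar decomposition
$$g(\Sigma)=\sum_{j=1}^b\big(e^{d_j}\mathbf e_j\mathbf e_j^T+e^{-d_j}\mathbf f_j\mathbf f_j^T\big),\qquad d_j\ge0 .$$
Here $\mathbf e_j,\mathbf f_j$ are the columns of $g_0^{1/2}u$, with $u\in Sp(2b,\mathbb R)\cap O(2b)$. The invariant volume is
$$d\mathrm{vol}=\frac{dX\,dY}{(\det Y)^{b+1}}\propto\prod_{i<j}|\cosh d_i-\cosh d_j|\prod_jd(\cosh d_j)\,du .$$
The eigenvalues of $\mathcal T$ are $\cosh^{-2}(d_j/2)$. In particular $0\le\mathcal T\le1$ and $T\le b$.

**(d) The Laguerre hard edge** [18]. Let $\xi_1,\dots,\xi_b>0$ have density proportional to $\prod_{i<j}|\xi_i-\xi_j|\,e^{-(c/b)\sum\xi_j}$. The mean density of the points $\zeta=\sqrt{8c\xi}$ converges, locally uniformly, to
$$\varrho(\zeta)=\frac\zeta2(J_1^2-J_0J_2)+\frac{J_1}2\Big(1-\int_0^\zeta J_1\Big)=\frac\zeta2(J_0^2+J_1^2)-\frac12J_0J_1 . \tag{4}$$

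## 3. Isospectral flows

### 3.1 Integration by parts

Restrict $H$ to an interval of $N\ge2b$ sites, and let $K=H-D$ with $D$ a fixed diagonal matrix. Let $W=h(K)$, where either $D=0$ and $h$ is smooth, or $W=K^{-1}$ and $\operatorname{Im}D$ is definite. Put $\check W_{nn'}=\operatorname{sgn}(n'-n)W_{nn'}$. The matrix $\Lambda(W)=W-\check W$ is lower triangular. The Toda vector field is
$$\mathcal XH=[\check W,K]=[K,\Lambda(W)].$$
The first form shows that $\mathcal XH$ is symmetric, and the second that it is banded. Also $\mathcal Xf(K)=[\check W,f(K)]$, so that
$$\operatorname{tr}P^\perp\mathcal Xf(K)=-\operatorname{tr}P\mathcal Xf(K)=2\sum_{n\le0<n'}W_{nn'}f(K)_{nn'} . \tag{5}$$
Let $\ell(W)=\sum_{j=1}^b(b+1-j)W_{jj}$, with sites counted from the left end. Let $r(W)$ be the same sum counted from the right end.

**Lemma 1.** *On the space of band matrices, $\operatorname{div}\mathcal X=r(W)-\ell(W)$.*

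*Proof.* Write $\lceil M\rceil$ for the symmetric matrix that equals $M$ on and above the diagonal. Write $W'Z$ for the derivative of $W$ in the direction $Z$. The derivative of $\mathcal XH$ is
$$\lceil[Z,\Lambda(W)]\rceil+\lceil[K,\Lambda(W'Z)]\rceil .$$
As a linear map of $Z$, the first term has trace $\sum_{n<n'\le n+b}(W_{n'n'}-W_{nn})=r-\ell$.

The second term sends every symmetric $Z$ to a band matrix, so its trace can be computed on all symmetric matrices. Since $[K,W'Z]=[W,Z]$, it equals $\lceil[W,Z]\rceil+[(W'Z)\check{\ },K]$. The first of these maps has trace $\sum_{n<n'}(W_{nn}-W_{n'n'})$. By cyclicity, the second has the trace of the map
$$A\mapsto(W'[A,K])\check{\ }=[A,W]\check{\ }$$
on antisymmetric matrices, which is $\sum_{n<n'}(W_{n'n'}-W_{nn})$. The two cancel. ∎

Because $\operatorname{tr}(K\mathcal XH)=0$, integration by parts gives
$$\langle\mathcal X\varphi\rangle=\Big\langle\varphi\,\big[\ell(W)-r(W)+\tfrac b2\operatorname{tr}(D\,\mathcal XH)\big]\Big\rangle . \tag{6}$$

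On the interval $\{1,\dots,N\}$ with $D=0$, we also let the coupling move, by $\mathcal XB=B\Lambda(W)_{11}$. This keeps $B$ triangular, adds $\ell(W)$ to the divergence, and gives $\mathcal X\Gamma=2h\Gamma$. Hence
$$\langle\mathcal X\varphi\rangle=\Big\langle\varphi\,\big[b\operatorname{tr}{\textstyle\int} h\,d\Gamma-r(W)\big]\Big\rangle . \tag{7}$$

In (6) and (7) we may take $W=\psi_k\psi_k^T$, where $\psi_k$ is the $k$-th eigenvector. The spectrum is almost surely simple, so this $W$ is locally of the form $h(H)$. A cutoff in the level spacings is conserved by $\mathcal X$ and can be removed afterwards. We write $\ell_k,r_k$ for the corresponding values of $\ell,r$. If $\gamma_N$ is the finite-volume version of $\gamma$, reflection symmetry gives
$$\Big\langle\sum_kf(\lambda_k)r_k\Big\rangle=b\int f\,d\gamma_N . \tag{8}$$

### 3.2 Density of states at the end of the wire

**Lemma 2.** *The density of $\gamma/b$ is Lipschitz, uniformly in $b$, and converges uniformly to*
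$$\gamma_0(\lambda)=\frac R{6\pi}\,(1-\lambda^2/R^2)_+^{3/2}.$$

*Proof.* In (7) take $h$ a polynomial and $\varphi=\sum_{n\le n_0}H_{nn}$, with $n_0$ and $N-n_0$ large. Then $r(W)$ is independent of $\varphi$. Using (5) on the left and Gaussian integration by parts on the right, we find
$$\int h'\,d\gamma=\sum_{n\le0<n'}\langle H_{nn'}h(H)_{nn'}\rangle=:\int h\,d\mathcal J .$$
Both measures have exponential moments, so $\gamma'=-\mathcal J$. By (3), applied conditionally on $B$, the signed measure $\mathcal J$ has density bounded by $Cb$. This proves the Lipschitz bound.

For $0<n'-n\le b$, fact (b) and the recursion for the semicircle moments give
$$b\langle H_{nn'}(H^k)_{nn'}\rangle=\sum_{i+j=k-1}\big\langle(H^i)_{nn}(H^j)_{n'n'}+(H^i)_{nn'}(H^j)_{nn'}\big\rangle\to\frac12\int\lambda^{k+1}d\rho .$$
There are $b(b+1)/2$ such pairs across the origin. So the moments of $\gamma/b$ converge to those of $\frac14\int_\lambda^\infty\lambda'\rho(\lambda')d\lambda'=\gamma_0(\lambda)$. Weak convergence and the Lipschitz bound imply uniform convergence. ∎

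### 3.3 Two bounds

**Lemma 3.** *There is a symmetric positive measure $\nu$ on $\mathbb R^2$, with marginals at most $b\gamma/2$, such that*
$$\langle\|[P,f(H)]\|_{HS}^2\rangle=\int|f(\lambda)-f(\lambda')|^2\,d\nu$$
*for $f(\lambda)=e^{-it\lambda}$ and for $f(\lambda)=(\lambda-z)^{-1}$.*

*Proof.* On a finite interval take
$$\nu_N=\Big\langle\sum_{k\ne l}(\psi_k^TP\psi_l)^2\,\delta_{(\lambda_k,\lambda_l)}\Big\rangle .$$
Its marginal gives $\lambda_k$ the weight $p_k(1-p_k)$, where $p_k=\|P\psi_k\|^2$. For $W=\psi_k\psi_k^T$, Eq. (5) gives $\mathcal Xp_k=-2p_k(1-p_k)$. By (6), for $f\ge0$,
$$2\langle f(\lambda_k)p_k(1-p_k)\rangle=\langle f(\lambda_k)p_k(r_k-\ell_k)\rangle\le\langle f(\lambda_k)r_k\rangle .$$
By (8) the marginal is at most $b\gamma_N/2$. Now let both ends of the interval go to infinity, and take a weak limit point of $\nu_N$. The commutator norms converge by Duhamel's formula and the resolvent identity, since $[P,H]$ has finite rank. ∎

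**Lemma 4.** *For every $y_L>0$, $\ \langle T(y_L,\eta)^2\rangle\le Cb^{5/3}\log b$.*

*Proof.* On $\{1,\dots,N\}$, let $w_k$ be the weight of $\lambda_k$ in $\operatorname{tr}\Gamma$. For $W=\psi_k\psi_k^T$ we have $\mathcal Xw_k=2w_k$. The function
$$q(w)=\frac12\int_w^\infty v^{-1/2}e^{-b(v-w)/2}dv$$
satisfies $2wq'-bwq=-\sqrt w$ and $q\le\sqrt{\pi/2b}$. Applying (7) to $f(\lambda_k)q(w_k)$ with $f\geq0$, and using (8), gives
$$\Big\langle\sum_kf(\lambda_k)\sqrt{w_k}\Big\rangle\le C\sqrt b\int f\,d\gamma_N .$$
The function $\operatorname{tr}(\cdot)^{1/2}$ is subadditive on positive matrices, so $\operatorname{tr}Y^{1/2}\le\sum_k\sqrt{\eta w_k}/|\lambda_k-E-i\eta|$. By (3), $\gamma_N$ has density at most $Cb$. Hence $\langle\operatorname{tr}Y^{1/2}\rangle\le C\sqrt b\log b$, and this passes to $N=\infty$ by Fatou's lemma.

Split $\operatorname{tr}\mathcal T$ according to whether the eigenvalues of $Y$ exceed $\epsilon$. By (2) and $\mathcal T\le1$,
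$$T\le\epsilon^{-1/2}\operatorname{tr}Y^{1/2}+4\epsilon\operatorname{tr}\operatorname{Im}G_{00}.$$
Choosing $\epsilon=b^{-1/3}$ gives $\langle T\rangle\le Cb^{2/3}\log b$. Finally use $T\le b$. ∎

### 3.4 Distribution of the self-energy

For a matrix $M$, let $M_{[j]}$ be its corner with indices $j,\dots,b$.

**Lemma 5.** *Let $z=E+i\eta$ and $\mathcal G=\eta\,g(\Sigma(z))$. The law of $\Sigma(z)$ is proportional to $e^{-U(\mathcal G)}d\mathrm{vol}$, where*
$$U=\frac b4\operatorname{tr}\mathcal G^{11}\mathcal G^{22}+\frac{bE}2\operatorname{tr}\mathcal G^{12}+\frac b2\operatorname{tr}\mathcal G^{22}+\frac12\sum_{j=1}^b\log\det(1+\mathcal G^{11})_{[j]} . \tag{9}$$
*The normalization $\mathcal Z(\eta)=\eta^{b(b+1)/2}\int e^{-U}d\mathrm{vol}$ satisfies*
$$-\partial_\eta\log\mathcal Z=b\operatorname{Im}\hat\gamma(z)+b^2\eta/2 . \tag{10}$$

*Proof.* On $\{1,\dots,N\}$, run the flow of $(B,H)$ with $h=-\log|\lambda-z|$ for unit time. Let $\mathcal L$ be the lower triangular Cholesky factor, $\mathcal L\mathcal L^T=|H-z|^{-2}$. The flow maps $H$ to $\tilde H=\mathcal L^{-1}H\mathcal L$, $B$ to $L=B\mathcal L_{11}$, and $\Gamma$ to $\tilde\Gamma=\Gamma/|\lambda-z|^2$.

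Its divergence is $r(W)$, and $\log\mathcal L_{nn}$ grows at the rate $W_{nn}$. The Jacobian is therefore
$$J=\prod_{k=1}^b\big(\text{last principal minor of order }k\text{ of }|H-z|^2\big)^{-1/2}.$$
It is bounded and depends only on the last $b$ rows of $H$.

Let $A$ and $B'$ be the blocks of $\tilde H$ that correspond to $A_1$ and $B_1$. Then
$$\Sigma=\int(\lambda-\bar z)\,d\tilde\Gamma=L(A-\bar z)L^T,$$
$$\operatorname{tr}BB^T=\operatorname{tr}\int|\lambda-z|^2d\tilde\Gamma=\operatorname{tr}L\big[(A-E)^2+\eta^2+B'B'^T\big]L^T .$$
Also $\operatorname{tr}H^2=\operatorname{tr}\tilde H^2$. Change variables in $\langle\varphi(\Sigma)J\rangle$ and let $N\to\infty$, so that $J$ becomes independent of $\Sigma$. We find that $\Sigma$ is distributed as $L(A-\bar z)L^T$ under the weight
$$\exp\Big\{-\frac b4\operatorname{tr}A^2-\frac b2\operatorname{tr}B'B'^T-\frac b2\operatorname{tr}L\big[(A-E)^2+\eta^2+B'B'^T\big]L^T\Big\}\,dA\,dB'\,dL . \tag{11}$$
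The logarithmic $\eta$-derivative of the total mass of (11) is $-b\langle\operatorname{tr}Y\rangle=-b\operatorname{Im}\hat\gamma(z)$, because $Y=\eta LL^T$.

In these variables,
$$\mathcal G^{11}=(LL^T)^{-1},\qquad\mathcal G^{22}=L[(A-E)^2+\eta^2]L^T,$$
$$\operatorname{tr}A^2=\operatorname{tr}\mathcal G^{11}\mathcal G^{22}+2E\operatorname{tr}\mathcal G^{12}+b(E^2-\eta^2).$$
Integrating over the columns of the triangular matrix $B'$ produces
$$\prod_j\det(1+L^TL)_{[j]}^{-1/2}=\prod_i|L_{ii}|^{-i}\prod_j\det(1+\mathcal G^{11})_{[j]}^{-1/2}.$$
Finally, $dX=|\det L|^{b+1}dA$ and $d(LL^T)\propto\prod_i|L_{ii}|^{b+1-i}dL$. Hence $\prod_i|L_{ii}|^{-i}dL\,dA\propto\eta^{b(b+1)/2}d\mathrm{vol}$. This gives (9) and (10). ∎

## 4. Transmission into a strong absorber

In this section $y=(\delta,\eta)$ and $c=\pi\gamma_0(E)>0$. Define
$$S_\infty(\sigma)=\int_0^\infty\frac{\varrho(\zeta)\,d\zeta}{\sigma+\zeta^2/8c}.$$

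**Proposition 6.** *As $b\to\infty$, $\ \langle T(\delta,\eta)\rangle\to2s\,S_\infty(2s)$.*

### 4.1 Polar coordinates

Put $x_j=\eta(\cosh d_j-1)$, so that $T=\sum_j2\eta/(2\eta+x_j)$. Given $Z_0$, Lemma 5 shows that $(x,u)$ has density
$$\mathcal Z^{-1}e^{-U(\mathcal G)}\prod_{i<j}|x_i-x_j|,$$
up to a constant depending only on $b$. In these coordinates
$$\mathcal G=\sum_j(x_j^+\mathbf e_j\mathbf e_j^T+x_j^-\mathbf f_j\mathbf f_j^T),\qquad x^\pm=\eta e^{\pm d}=x+\eta\pm\sqrt{x^2+2\eta x}.$$
Below, $\partial_\eta$ is taken at fixed $x,u,Z_0$. One finds $\partial_\eta\mathcal G=2\mathcal M$, where
$$\mathcal M=\sum_j\frac{\mathbf e_j\mathbf e_j^T+e^{-d_j}\mathbf f_j\mathbf f_j^T}{1+e^{-d_j}}=\big(g_0^{-1}+g(\Sigma)^{-1}\big)^{-1}\le g_0 .$$
Its diagonal blocks are
$$\mathcal M^{11}=\operatorname{Im}G_{00},\qquad \mathcal M^{22}=B(\operatorname{Im}G_{11})B^T . \tag{12}$$
Indeed, by Schur's formula $(\mathcal M^{11})^{-1}=Y_0+Y+(X-X_0)(Y_0+Y)^{-1}(X-X_0)$, which is the first identity. Applying it to $-Z_0^{-1}$ and $-\Sigma^{-1}$ exchanges the two blocks and gives the second.

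For a positive operator $O$ and a projection $\Pi$, one has $(\Pi O^{-1}\Pi)^{-1}\le\Pi O\Pi$ on the range of $\Pi$. We apply this to $O=|H_--E-i\delta|^2$ and to $O=|H_+-z|^2$. Since $g_0^{11}\le1/\delta$ and $g_0^{22}=(\operatorname{Im}m_-)^{-1}$, it gives
$$\|g_0\|\le C\kappa^2/\delta,\qquad\mathcal G^{11}\le C\kappa^2(BB^T)^{-1}.$$
The Cauchy–Schwarz inequality for the matrix measure $\Gamma/|\lambda-z|^2$ gives $\mathcal G^{22}\le BB^T$.

For $w=(w_1,w_2)\in\mathbb R^{2b}$, set $\|w\|_*^2=|w_1|^2+|B^{-1}w_2|^2$. Differentiating (9) and using these bounds, we get
$$|w^T\nabla U\,w|\le Cb\kappa^2\|w\|_*^2 . \tag{13}$$
Let $\alpha_j=\mathbf e_j^T\nabla U\,\mathbf e_j$ and $\beta_j=\mathbf f_j^T\nabla U\,\mathbf f_j$. Then
$$\partial_{x_j}U=\frac{2(\alpha_j-e^{-2d_j}\beta_j)}{1-e^{-2d_j}},\qquad \partial_\eta U=\sum_j\frac{2(\alpha_j+e^{-d_j}\beta_j)}{1+e^{-d_j}} . \tag{14}$$
By (12), (13) and (3),
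$$\Big\langle\sum_j\big(|\alpha_j|+e^{-d_j}|\beta_j|\big)\Big\rangle\le Cb^2 . \tag{15}$$

### 4.2 The loop equation

Rescale $\xi_j=b^2x_j$, and for $\sigma>0$ put
$$S(\sigma)=\sum_j\frac1{\xi_j+\sigma},\qquad \Theta(\sigma)=\sum_j\log\Big(1+\frac\sigma{\xi_j}\Big),\qquad \theta_j=\frac{\xi_j}{\xi_j+\sigma}.$$
The vector field $\sum_j\theta_j\partial_{\xi_j}$ is tangent to the boundary $\xi_j=0$. Integration by parts gives
$$\Big\langle\frac\sigma2(S^2-S')\varphi+\sum_j\theta_j\partial_{\xi_j}\varphi\Big\rangle=\langle\varphi\,c_\sigma\rangle,\qquad c_\sigma=b^{-2}\sum_j\theta_j\partial_{x_j}U . \tag{16}$$
We have $\theta_j/(1-e^{-2d_j})\le1+\sqrt{s/\sigma}$. Taking $\varphi=1$ and using (14) and (15), we obtain
$$\sigma\langle S(\sigma)^2\rangle\le C(1+\sigma^{-1/2}),\qquad\langle\Theta(\sigma)^2\rangle^{1/2}\le C(\sigma^{1/4}+\sigma^{1/2}). \tag{17}$$
The second bound follows from the first because $\Theta'=S$. Since $T=2sS(2s)$, we also get $\langle T\rangle\le C$.

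We now show that, for each fixed $\sigma$,
$$\langle|c_\sigma-c|\rangle\to0 . \tag{18}$$

*Step 1: a small remainder.* Let $\mathcal R=\sum_je^{-d_j}(\|\mathbf e_j\|_*^2+\|\mathbf f_j\|_*^2)$. Let $V$ be spanned by the right singular vectors of $B$ whose singular values are below $\epsilon\le1$. Split $B^{-1}w_2$ into its components along $V$ and $V^\perp$. Using (12) and $\sum_je^{-d_j}\le T$, we find
$$\mathcal R\le2\operatorname{tr}_V\operatorname{Im}G_{11}+2\epsilon^{-2}\|g_0\|\,T .$$
By (3), $\langle\mathcal R\rangle\le C\sqrt{b\langle\dim V\rangle}+C\epsilon^{-2}b^{7/8}$. Let $b\to\infty$ and then $\epsilon\to0$. Fact (b) gives $\langle\mathcal R\rangle=o(b)$.

*Step 2: comparison with $\partial_\eta U$.* By (14), in both $b^2c_\sigma$ and $\partial_\eta U$ the coefficient of $\alpha_j$ is $2+O(e^{-d_j})$ and that of $\beta_j$ is $O(e^{-d_j})$. By (13), their difference is $O(b\kappa^2\mathcal R)$, which is $o(b^2)$ in the mean.

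*Step 3: concentration of $\partial_\eta U$.* Given $Z_0$,
$$\langle\partial_\eta U\rangle=-\partial_\eta\log\mathcal Z,\qquad \operatorname{Var}(\partial_\eta U)=\partial^2_\eta\log\mathcal Z+\langle\partial_\eta^2U\rangle .$$
Differentiation under the integral is justified because, at fixed $b$, both derivatives of $U$ are bounded by polynomials in $\kappa$, locally uniformly in $\eta$. Equation (10) and Lemma 2 show that the mean is $b^2(c+o(1))$, independently of $Z_0$, and that $\partial_\eta^2\log\mathcal Z=o(b^4)$.

Next, $|\partial_\eta^2x^\pm|=\tanh^2(d/2)/(\eta\sinh d)\le Ce^{-d}/\eta$, and the last term of (9) is concave. Therefore
$$\partial_\eta^2U\le Cb\kappa^2\mathcal R/\eta+2b\operatorname{tr}\mathcal M^{11}\mathcal M^{22}\le Cb^3\kappa^2\mathcal R+C\kappa^4b^2\delta^{-2}.$$
The average of the right side is $o(b^4)$. This proves (18).

### 4.3 Identification of the limit

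Let
$$\psi_n(\sigma_1,\dots,\sigma_n)=\Big\langle\exp\Big(-\tfrac12\sum_i\Theta(\sigma_i)\Big)\Big\rangle,\qquad\psi_0=1 .$$
These functions are symmetric, analytic and bounded by 1 for $\operatorname{Re}\sigma_i>0$. Along a subsequence they therefore converge with all derivatives. Insert the exponential as $\varphi$ in (16), with $\sigma=\sigma_1$. By (18), every limit satisfies
$$2\sigma_1\partial_1^2\psi_n+\sum_{i=2}^n\frac{\sigma_i}{\sigma_1-\sigma_i}(\partial_1-\partial_i)\psi_n=c\,\psi_n . \tag{19}$$

By (17), $\psi_n\to\psi_{n-1}$ uniformly as $\sigma_n\to0$. The bounded nonnegative solution $\psi_1$ of $2\sigma\psi_1''=c\psi_1$ must vanish at infinity. Since $0\le\psi_n\le\psi_1(\max_i\sigma_i)$, so does $\psi_n$.

These conditions determine $\psi_n$, by induction on $n$. The difference $\chi$ of two solutions vanishes on the boundary of the orthant and at infinity. Suppose that it has a positive maximum. There $\partial_1^2\chi\le0$, and the terms of (19) with $\sigma_i\ne\sigma_1$ vanish. The terms with $\sigma_i=\sigma_1$ equal $\frac{\sigma_1}2(\partial_1-\partial_i)^2\chi\le0$. This contradicts $c\chi>0$. The same argument applies to $-\chi$.

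The Laguerre ensemble of fact (d) obeys (16) with $c_\sigma=c(1-\sigma S(\sigma)/b)$. It therefore obeys (17) and (18), and has the same limits $\psi_n$. For that ensemble $\langle S(\sigma)\rangle\to S_\infty(\sigma)$ by (4). The contribution of the points $\xi_j>\xi_*$ is at most $2\langle S(\xi_*)\rangle=O(\xi_*^{-1/2})$.

The numbers $\psi_n(\sigma,\dots,\sigma)$ are the moments of $e^{-\Theta(\sigma)/2}\in[0,1]$. Thus $\Theta(\sigma)$ has the same limiting law in both ensembles, and by (17) the same limiting mean. Since $\langle\Theta(\sigma)\rangle$ is concave, its derivative $\langle S(\sigma)\rangle$ also converges to $S_\infty(\sigma)$ for the band matrix. Setting $\sigma=2s$ proves Proposition 6. ∎

## 5. Removing the absorber

The dynamics requires equal absorption on both sides. Put
$$C(E,\eta)=\langle\|P(H-E-i\eta)^{-1}P^\perp\|_{HS}^2\rangle,\qquad a(\eta)=\frac{\delta-\eta}{2\delta\eta}\,\langle T(\delta,\eta)\rangle .$$

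**Proposition 7.** *Locally uniformly in $s$, $\ a'(\eta)=-2C(E,\eta)+o(b^4)$.*

### 5.1 An identity for two absorption profiles

For two pairs $y,v$, with all sums running over $n\le0<n'$, define
$$\mathcal C(y;v)=\sum G^y_{nn'}\overline{G^v_{nn'}},\qquad \varphi_y=\sum(G^y_{nn'})^2,\qquad Q_v=\sum H_{nn'}\overline{G^v_{nn'}},$$
$$\omega(y;v)=(y_L+v_L-y_R-v_R)\operatorname{Re}\langle\mathcal C(y;v)\rangle .$$
The function $\omega$ is symmetric under $y\leftrightarrow v$. By Cauchy–Schwarz,
$$|\varphi_y|\le\frac{T(y)}{4y_Ly_R},\qquad|\mathcal C(y;v)|\le\frac b{4\sqrt{y_Ly_Rv_Lv_R}} . \tag{20}$$
We claim that
$$\partial_{y_L}\partial_{y_R}\omega(y;v)=\frac b2(v_L-v_R)\operatorname{Re}\operatorname{Cov}(\varphi_y,Q_v), \tag{21}$$
where $\operatorname{Cov}(\varphi,Q)=\langle\varphi Q\rangle-\langle\varphi\rangle\langle Q\rangle$.

On a finite interval, use the flow with $W=\overline{G^v}$, so that $D=E-iv_LP^\perp-iv_RP$. The matrix $K_y=(G^y)^{-1}$ differs from $K$ by a diagonal matrix. A direct computation, together with (5), gives
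$$\mathcal X\log\det K_y=-2i(y_L+v_L-y_R-v_R)\,\mathcal C(y;v),$$
$$\operatorname{tr}(D\,\mathcal XH)=-2i(v_L-v_R)Q_v .$$
Apply (6) to $\varphi_y=\partial_{y_L}\partial_{y_R}\log\det K_y$, and subtract $\langle\varphi_y\rangle$ times (6) for $\varphi=1$. This yields (21) with an extra term proportional to $\operatorname{Cov}(\varphi_y,\ell-r)$.

Now integrate over a rectangle in $y$ and send both ends of the interval to infinity, at fixed $b$. The bounded variables $\varphi_y,\ell,r$ are approximated in probability by functions of finitely many entries, near the origin and near the two ends respectively. The extra covariance therefore vanishes, which proves (21).

### 5.2 Estimates

We need the bounds
$$\langle|Q_{(\eta,\eta)}|\rangle\le Cb\log b,\qquad \langle|Q_v|^2\rangle^{1/2}\le Cb\log b\quad\text{for }v=(\delta,\eta),\ (\eta,\delta). \tag{22}$$

Let $\Pi$ project on two consecutive blocks. Let $G(\lambda)$ be the resolvent at energy $\lambda$ with both absorption rates reduced by $\eta/2$. Then
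$$\Pi G^v\Pi=\frac1\pi\int\frac{\Pi\operatorname{Im}G(\lambda)\Pi}{\lambda-E-i\eta/2}\,d\lambda,\qquad\frac1\pi\int\Pi\operatorname{Im}G(\lambda)\Pi\,d\lambda=\Pi .$$
The region $|\lambda-E|>1$ contributes at most $2b$ to the trace norm $\|\Pi G^v\Pi\|_1$. By (3) and Minkowski's inequality, the rest is $O(b\log b)$ in the mean. It is also $O(b\log b)$ in root mean square if both blocks lie on the side with absorption $\delta$.

Since $\bar Q_v=\operatorname{tr}BG_{10}$, the first bound in (22) follows. For $v=(\delta,\eta)$, use
$$BG_{10}=1-(A_0-E-i\delta)G_{00}-B_{-1}^TG_{-1,0},$$
whose right side involves only strongly absorbing blocks. The case $v=(\eta,\delta)$ follows by reflection.

Write $\mathcal D(y_L;v_L,v_R)=\partial_{y_R}\omega(y;v)|_{y_R=\eta}$. Since $a(\eta)=\omega((\delta,\eta);(\delta,\eta))$, we have $a'=2\mathcal D(\delta;\delta,\eta)$. Three facts finish the proof.

First, integrate (21) over $\eta\le y_L\le\delta$. For $v=(\delta,\eta)$ and $v=(\eta,\delta)$, Lemma 4, (20) and (22) give
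$$|\mathcal D(\delta;v)-\mathcal D(\eta;v)|\le C\,b\delta\cdot\frac{b^{5/6}}\eta\cdot b\,\log^3b=O(b^{4-1/24}\log^3b). \tag{23}$$

Second, exchange $y$ and $v$ in (21), integrate over $v\in[\eta,\delta]^2$, and differentiate in $y_R$ at $y=(\eta,\eta)$. The factor $y_L-y_R$ vanishes there, so
$$\mathcal D(\eta;\delta,\delta)-\mathcal D(\eta;\delta,\eta)-\mathcal D(\eta;\eta,\delta)+\mathcal D(\eta;\eta,\eta)=-\frac b2\operatorname{Re}\operatorname{Cov}\Big(\iint\varphi_v\,dv,\;Q_{(\eta,\eta)}\Big). \tag{24}$$
By (20) and (22), the right side is $O(b^3\log^3b)$.

Third, whenever $y_L+v_L=\eta+v_R$, we have $\mathcal D=-\operatorname{Re}\langle\mathcal C\rangle$. Hence $\mathcal D(\eta;\eta,\eta)=-C(E,\eta)$. By (20), both $\mathcal D(\eta;\delta,\delta)$ and $\mathcal D(\delta;\eta,\delta)$ are $O(b/\eta\delta)=O(b^{4-1/8})$.

By (23), $\mathcal D(\eta;\eta,\delta)$ is then $o(b^4)$ as well. Equation (24) gives $\mathcal D(\eta;\delta,\eta)=-C+o(b^4)$. A last use of (23) proves Proposition 7. ∎

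## 6. Diffusion suppression and scaling properties

### 6.1 Proof of the theorem

Propositions 6 and 7 give, for $|E|<R$ and $0<s_1<s_2$,
$$\int_{s_1}^{s_2}b^{-4}C(E,s/b^2)\,ds\to-\int_{s_1}^{s_2}S_\infty'(2s)\,ds . \tag{25}$$
By Lemma 3, for every real $E$,
$$b^{-4}C(E,\eta)\le\frac{\operatorname{Im}\hat\gamma(E+i\eta)}{bs}.$$
By Lemma 2, the right side converges to $\pi\gamma_0(E)/s$, both pointwise and in $L^1(dE)$. We may therefore integrate (25) over $E$, and the energies $|E|\ge R$ do not contribute.

Use Weber's integral
$$\int_0^\infty\zeta J_k(\zeta)^2e^{-\zeta^2/2u}d\zeta=ue^{-u}I_k(u),$$
together with $J_0J_1=-\frac12(J_0^2)'$. From (4) we obtain
$$t\int_0^\infty\varrho(\zeta)\,e^{-t\zeta^2/8c}d\zeta=cF(4c/t),$$
and consequently
$$-S_\infty'(2s)=\int_0^\infty e^{-2st}\,cF(4c/t)\,dt . \tag{26}$$

Exactly $|n|$ pairs of sites at distance $|n|$ straddle the origin. Translation invariance therefore gives
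$$m(b,t)=\langle\|[P,e^{-itH}]\|_{HS}^2\rangle .$$
Let $f_b(t)=b^{-2}m(b,b^2t)$, in the rescaled units. By Parseval's identity,
$$\int_0^\infty e^{-2st}f_b(t)\,dt=\frac1{\pi b^4}\int C(E,s/b^2)\,dE .$$
These transforms are monotone in $s$. So (25) and (26) show that they converge pointwise to the Laplace transform of
$$\Psi(t)=\int_{-R}^R\gamma_0(E)\,F\big(4\pi\gamma_0(E)/t\big)\,dE=\Phi\Big(\frac{3t}{4\sqrt2}\Big).$$

It remains to invert the transform. By Lemma 3,
$$f_b(t)=\int(1-\cos\omega t)\,\hat\nu_b(d\omega),$$
where $\hat\nu_b$ is a positive measure of mass at most $(b+1)/2b$. Take any weak limit point $\hat\nu$ on $[-\infty,\infty]$. Uniqueness of Laplace transforms gives
$$\Psi(t)=\int_{\mathbb R}(1-\cos\omega t)\,d\hat\nu+\hat\nu(\{\pm\infty\}),\qquad t>0 .$$
Since $\Psi(0+)=0$, no mass escapes to infinity. Weak convergence on $\mathbb R$ then implies $f_b\to\Psi$ locally uniformly. In the original time units this is statement (i).

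The long-time average of $f_b$ equals $\hat\nu_b(\mathbb R\setminus\{0\})$, which gives $m_\infty(b)\le b(b+1)/2$. Moreover $\hat\nu(\mathbb R\setminus\{0\})=\Psi(\infty)=1/2$, which exhausts the available mass. Hence $\hat\nu(\{0\})=0$, and the masses of $\hat\nu_b$ tend to $1/2$. For every $\epsilon>0$, the average of $f_b$ over $[0,t]$ differs from the mass of $\hat\nu_b$ by at most $\hat\nu_b([-\epsilon,\epsilon])+1/(\epsilon t)$. Together with (i), this gives the uniform convergence in (ii). ∎

### 6.2 Diffusive time scale

For large $u$, $F(u)=4(2\pi u)^{-1/2}-u^{-1}+O(u^{-3/2})$. As $\tau\to0$, therefore,
$$\Phi(\tau)=\frac{16\sqrt\tau}{3\pi\sqrt{2\pi}}\int_{-1}^1(1-x^2)^{3/4}dx-\frac{8\tau}{3\pi}+O(\tau^{3/2}).$$
The first term is the mean distance for classical diffusion, averaged over the semicircle law. The variance at energy $E$ grows at the rate $\frac{4\pi}3b^3\rho(E)$, where time and $\rho$ are taken in the original units.

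The second term is the weak-localization correction. Its relative size is $\sqrt\tau$, in line with the early deviations from linear growth reported in [2].

### 6.3 Relaxation time scale

For small $u$, $F(u)=1-u/4+O(u^2)$. As $\tau\to\infty$,
$$\Phi(\tau)=\frac12-\frac{32}{105\pi\tau}+O(\tau^{-2}).$$
The limiting curve for the mean distance thus relaxes with exponent exactly 1 and without a logarithm. The plateau $b^2/2$ may be compared with the value $2l_m\approx0.58\,b^2$ implied by the profile fitted in [2] for $b\le12$.

For the mean square displacement, Cauchy–Schwarz gives $M\ge m^2$. Hence
$$\liminf_{b\to\infty}b^{-4}M(b,\tau t_D)\ge\Phi(\tau)^2 .$$
So $M$ is already of order $b^4$ at times of order $b^{3/2}$. The scaling in $t/b^2$ seen at small band sizes in [2] cannot describe the crossover as $b\to\infty$.

## 7. Conclusions

We have proved that the mean width of a wave packet in the Gaussian band ensemble follows the parameter-free law (1) throughout the passage from diffusion to localization. The law fixes the time scale $b^{3/2}$, the weak-localization correction, the relaxation exponent and the plateau $b^2/2$.

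The method applies to $\langle|n|\rangle$ because this quantity measures the probability exchanged across a single cut of the wire. The second moment involves two cuts. Its scaling function, and the sample-to-sample fluctuations studied in [2, 3], are not determined here.
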